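\documentclass[11pt,twoside]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\bH}{\mathbb H}
\newcommand{\G}{\mathrm G}
\newcommand{\M}{\mathrm M}
\newcommand{\Y}{\mathrm Y}
\newcommand{\Sg}{\mathrm S}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\cO}{\mathcal O}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Spin(7)-manifolds with large symmetry group]{Asymptotically conical Spin(7)-manifolds with large symmetry group}
\author{Claude}
\date{Autonomous unpublished manuscript}

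\begin{document}

\begin{abstract}
We construct a two-parameter and a three-parameter family of complete, asymptotically conical metrics with holonomy $\Spin(7)$, on which $\SU(2)^3$ acts with cohomogeneity two. The underlying manifolds retract onto chains of two and three Cayley $4$-spheres, whose volumes can be prescribed arbitrarily. The links at infinity are inhomogeneous proper nearly parallel $\G_2$-structures on $\Sg^3\times\Sg^4$ and on $\Sg^7$. The proof reduces the holonomy condition to one scalar equation on a polygonal domain, which is solved by a convexity argument.
\end{abstract}

\maketitle

\section{Introduction}

A $\Spin(7)$-structure on an $8$-manifold is a $4$-form $\Phi$ which is pointwise equivalent to the Cayley form. When $d\Phi=0$, the induced metric is Ricci-flat and its holonomy lies in $\Spin(7)$. Such a structure on a Riemannian cone amounts to a nearly parallel $\G_2$-structure (NP-structure) on the link \cite{Ba}. The NP-structure is called \emph{proper} when the cone has full holonomy. Two basic problems are to find these cones, and to resolve them by complete manifolds. The resolutions are the local models for degenerations of $\Spin(7)$-manifolds at isolated points.

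Bryant and Salamon \cite{BS} resolved the cone over the squashed $7$-sphere. Lehmann \cite{L} and Chi \cite{C1,C2} resolved cones over Aloff--Wallach spaces. As far as we know, these are the smooth asymptotically conical examples with full holonomy in the literature. All of them have cohomogeneity one and a homogeneous link, and come from ordinary differential equations. Foscolo \cite{F} obtained many further complete examples by perturbing collapsed circle bundles, and these have less than Euclidean volume growth. Local examples of cohomogeneity two under $\mathrm T^3\times\SU(2)$ appear in \cite{MS}.

As for the links, the homogeneous ones are classified in \cite{FKMS}, where proper NP-structures are also obtained by squashing $3$-Sasakian metrics. After the work of Foscolo and Haskins on nearly K\"ahler manifolds \cite{FH}, Podest\`a \cite{P} found a one-parameter family of NP-structures on $\Sg^3\times\R^4$ invariant under $\G=\SU(2)^3$. He left open whether an inhomogeneous member extends to a compact manifold, and reported numerical evidence against it. Recently Salamon and Singhal \cite{SS} gave a computer-assisted construction of an inhomogeneous proper NP-structure on the Berger space, and Zhou \cite{Z} outlined further examples obtained by gluing.

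Here we let $\G$ act in dimension eight, with principal orbits $\Sg^3\times\Sg^3$ of codimension two, and we produce the cones and their resolutions together. Our main result, Theorem \ref{Main}, gives for $n=3,4$ complete asymptotically conical manifolds with holonomy $\Spin(7)$ which retract onto a chain of $n-1$ Cayley spheres. As for the chain of $2$-spheres in an ALE space of type $A_{n-1}$, the volumes of the spheres are arbitrary. The asymptotic cone depends only on $n$. Its link is an inhomogeneous proper NP-structure on $\Sg^3\times\Sg^4$ for $n=3$, and on $\Sg^7$ for $n=4$. In particular, two inhomogeneous members of Podest\`a's family do close up. We prove smooth convergence to the cone, but not a polynomial rate of convergence.

No gluing and no computer calculation is involved. The key fact is that $d\Phi=0$ becomes a single quasilinear elliptic equation for a function of two variables, whose domain is the exterior of a locally convex polygonal line with $n$ vertices. The equation is compatible with taking convex envelopes, in the sense of Alvarez, Lasry and Lions \cite{ALL}, so Perron's method yields a convex solution. An upper barrier exists when the total angle $(2n+3)\pi/3$ of the domain is less than $4\pi$, and this is the source of the bound $n\le4$. Convexity then controls the solution at the boundary, where the equation degenerates.

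Section 2 introduces the manifolds and the invariant forms. In Section 3 we derive the equation (Proposition \ref{eqn}), solve it (Proposition \ref{exist}), and extend the resulting structure over the singular orbits. Section 4 contains the main theorem and the properties of the links.

\bigskip
\noindent{\bf Notation.} Indices which refer to the three factors of $\G$ are taken modulo $3$, and $(j,k,l)$ is a cyclic permutation of $(1,2,3)$. The letter $C$ denotes positive constants, and $A\asymp B$ means $C^{-1}B\le A\le CB$.

\section{Preliminaries}

\subsection{The manifolds $\M_n$ and the action of $\G$}\label{domain}

The group $\G=\G_1\times\G_2\times\G_3$, with $\G_j=\SU(2)$, acts on $\bH^2$ by $(q_1,q_2)\mapsto(g_1q_1g_3^{-1},g_2q_2g_3^{-1})$. It is transitive on $\Y=\Sg^3\times\Sg^3$, with the diagonal subgroup $\mathrm H$ as isotropy.

We identify the plane $\{y\in\R^3:y_1+y_2+y_3=0\}$ with $\C$ so that $y_j=\langle e^{i\phi_j},y\rangle$, where $\phi_j=2\pi j/3$. Given $n\ge1$ and $L=(L_1,\dots,L_{n-1})$ with $L_j\ge0$, define vertices by $v_1=0$ and $v_{j+1}=v_j+iL_je^{i\phi_j}$, and edges by
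\[
E_0=v_1-i\R_{\ge0},\qquad E_j=[v_j,v_{j+1}]\quad(0<j<n),\qquad E_n=v_n+ie^{i\phi_n}\R_{\ge0}.
\]
Let $D=D_L$ be the flat surface obtained by gluing in succession the strips $E_j+e^{i\phi_j}\R_{\ge0}$ and the sectors at $v_j$ spanned by $e^{i\phi_{j-1}}$ and $e^{i\phi_j}$. Its interior $D^\circ$ is immersed in the plane, and we use $y$ as a local coordinate. If all $L_j>0$, each vertex has interior angle $5\pi/3$. For $L=0$ we get a sector $C_n$ of angle $(2n+3)\pi/3$.

For $\phi\in[\phi_{j-1},\phi_j]$ put $h(\phi)=\langle e^{i\phi},v_j\rangle$. The function $re^{i\phi}\mapsto rh(\phi)$ is convex on every range of angles shorter than $\pi$. For $\phi\in[\phi_0,\phi_n]$, the half-plane $\langle e^{i\phi},y\rangle>h(\phi)$ lifts to a subset $P_\phi\subset D^\circ$ which rests on the vertex or edge with normal $e^{i\phi}$. These sets cover $D^\circ$. Two of them, $P_\phi$ and $P_\psi$, meet as they do in the plane if $|\phi-\psi|<\pi$, and are disjoint otherwise.

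When all $L_j>0$, let $\M_n$ be the quotient of $D\times\Y$ in which the $\G_j$-orbits are collapsed over $E_j$ and all of $\Y$ is collapsed over each vertex. Over each bounded edge lies a $4$-sphere. The retraction of $D$ along the normals onto $\partial D$, and then onto the bounded edges, lifts to $\M_n$. Thus $\M_n$ deformation retracts onto a chain of $n-1$ four-spheres. It is $3$-connected and $b_4(\M_n)=n-1$. Its smooth structure will be obtained together with the metric.

\subsection{Invariant $\Spin(7)$-structures}

Let $\xi^a,\eta^a$ $(a=1,2,3)$ be the components of $q_1^{-1}dq_1$ and $q_2^{-1}dq_2$, so that $d\xi^1=-2\xi^{23}$ and so on. We also regard $\xi,\eta$ as the coordinates of $\R^2$, and we put $e_1=(1,0)$, $e_2=(0,1)$, $e_3=(-1,-1)$. A linear form $w=w_1\xi+w_2\eta$ gives three $1$-forms $w^a=w_1\xi^a+w_2\eta^a$ on $\Y$. There is a linear map $f\mapsto[f]$ from binary cubics to invariant $3$-forms which sends the cube of $w$ to the wedge product of these three $1$-forms. With $\omega=\sum_a\xi^a\wedge\eta^a$ and $f_0=\xi\eta(\xi-\eta)$, the structure equations give (compare \cite[\S2.2]{P})
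\begin{equation}\label{d}
d\omega=-6[f_0],\qquad d[f]=-\tfrac13\big(f(e_1)+f(e_2)+f(e_3)\big)\,\omega^2 .
\end{equation}
From now on $w^2,w^3$ denote powers of $w$.

Let $\zeta$ be a complex $1$-form on a surface with $\sigma:=\frac i2\zeta\wedge\bar\zeta\ne0$. Let $w$ be a complex linear form, depending on the point of the surface, with $\rho:=\Im(\bar w_1w_2)>0$. Then
\begin{equation}\label{Phi}
\Phi=\tfrac12(\sigma+\rho\,\omega)^2-\Re\big(\zeta\wedge[w^3]\big)
\end{equation}
is a $\G$-invariant $\Spin(7)$-structure on the product of the surface with $\Y$. The form $\zeta$ and the three $1$-forms given by $w$ make up a unitary coframe for it.

The numbers $w_j=w(e_j)$ add up to zero, so they are the sides of a triangle. Note that $|w_j|$ is the length of the Killing field of a unit imaginary quaternion in $\G_j$. Let $c_j$ be the cotangent of the angle opposite to $w_j$. Then
\begin{equation}\label{tri}
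\begin{gathered}
\bar w_kw_l=\rho(i-c_j),\qquad |w_j|^2=\rho(c_k+c_l),\qquad \textstyle\sum_jc_jw_j^2=0,\\
c_1c_2+c_2c_3+c_3c_1=1,\qquad (c_j+c_k)(c_j+c_l)=1+c_j^2 .
\end{gathered}
\end{equation}
We consider triangles which are neither obtuse nor equilateral. For these the quantities
\[
\begin{gathered}
N=\prod_j(c_k+c_l),\qquad T=\sum_jc_j^2-1=\tfrac12\sum_j(c_k-c_l)^2,\\
Q=\sum_jc_j-9c_1c_2c_3=\sum_jc_j(c_k-c_l)^2
\end{gathered}
\]
are positive. We also put
\begin{equation}\label{az}
a_j=3c_j^2-1=\rho^{-3}\Im(\bar w_k^3w_l^3),\qquad
z_j=\frac{w_j^3}{w_1w_2w_3}=\frac{(c_k-i)(c_l+i)}{1+c_j^2}.
\end{equation}
Then $\sum z_j=3$, and the real and imaginary parts of $(w_1^3,w_2^3,w_3^3)$ span the plane in $\R^3$ orthogonal to $a=(a_1,a_2,a_3)$.

The shape of the triangle is encoded by the following covector on the $y$-plane:
\begin{equation}\label{p}
p(c)=T^{-1}\textstyle\sum_jc_j^2\,dy_j .
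\end{equation}
Write an arbitrary covector as $p=\sum p_jdy_j$ with $\min p_j=0$. If $p_l=0$, put $\nu(p)=p_j+p_k-\sqrt{p_jp_k}$.

\begin{lemma}\label{shape}
The map $c\mapsto p(c)$ is a bijection onto $\cO:=\{\nu\ge1\}\setminus\{dy_1,dy_2,dy_3\}$. Its inverse extends smoothly to an open neighbourhood $\mathcal U$ of $\cO$. If $p\to dy_j$ in $\cO$, then $c_k,c_l\to0$.
\end{lemma}

\begin{proof}
The numbers $m_j=c_j/\sqrt T$ range over all triples $m\ge0$ with $\sum(m_k-m_l)^2=2$, except the three coordinate vectors. Given $p\neq0$, we must have $m_j=\sqrt{p_j+t}$ for some $t\ge0$. As $t$ increases, $\sum(m_k-m_l)^2$ decreases strictly from $2\nu(p)$ to $0$. This gives the bijection. It also shows that $m_k,m_l\to0$ and $m_j\to1$ as $p\to dy_j$, and then $(c_k+c_l)^2\le(m_k+m_l)/m_j\to0$.

A vector $\dot m$ in the kernel of the differential has $m_j\dot m_j$ independent of $j$, and satisfies $\sum(m_k-m_l)(\dot m_k-\dot m_l)=0$. These conditions force $\dot m=0$, also when one $m_j$ vanishes.
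\end{proof}

\section{Invariant torsion-free structures and their equation}

Let $\ell>0$ be a smooth function on an open subset of $D^\circ$ with $d\ell\in\cO$. Put
\[
u_j=\tfrac13(\ell-y_j),\qquad \rho=\sqrt{2\ell/3},
\]
and define $c$ by $p(c)=d\ell$. The pair $(c,\rho)$ determines $w$ up to a phase. Equation \eqref{p} says that $\sum a_jdu_j=0$, so there is a unique $\zeta$ with
\begin{equation}\label{W}
du_j=\Re(\zeta w_j^3),\qquad j=1,2,3 .
\end{equation}
The form \eqref{Phi} does not depend on the phase, and we call it $\Phi_\ell$. Finally, define a complex vector $Z$ and a function $\beta$, both depending smoothly on $p\in\mathcal U$, by
\[
dy_j(Z)=1-z_j,\qquad \beta=\frac Q{NT}.
\]
At $p=d\ell$ we have $du_j(Z)=z_j/3$ and $d\ell(Z)=1$. The vectors $\Re Z$ and $\Im Z$ are independent, so the following equation is elliptic.

\begin{proposition}\label{eqn}
The form $\Phi_\ell$ is closed if and only if
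\begin{equation}\label{E}
\ell\;D^2\ell(Z,\bar Z)=\beta ,
\end{equation}
where $D^2$ is the Euclidean Hessian and $Z,\beta$ are evaluated at $d\ell$.
\end{proposition}

\begin{proof}
Let $F=\Re(\zeta\otimes w^3)$, a $1$-form with values in cubics. Since $\sum F(e_j)=d\ell=3\rho\,d\rho$, the equations \eqref{d} give $d\Phi_\ell=-[\,dF+6\rho\,\sigma f_0\,]$.

Choose a complex coordinate $z$ with $\zeta=\lambda\,dz$, and put $\Gamma=2|\lambda|^{-2}\partial_{\bar z}(\lambda w^3)$. Then $dF=-\sigma\Im\Gamma$ and $\Gamma(e_j)=\Delta u_j$, where $\Delta$ is the Laplacian of $|\zeta|^2$. The cubic $\Gamma$ is $w^2$ times a linear form, so $\sum\Delta u_j/w_j^2=0$. The real solutions of this linear relation form a line. By \eqref{tri} there is therefore a real function $\mu$ with
\begin{equation}\label{mu}
\Delta u_j=\mu\,c_j(c_k+c_l)^2,\qquad \Gamma=\mu\rho^{-2}\,w^2\,(c_1\bar w_1^2\,\xi+c_2\bar w_2^2\,\eta).
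\end{equation}
Now $\Im\Gamma$ vanishes at the three vectors $e_j$, and its coefficient of $\xi^2\eta$ is $\mu(2c_2c_3+2c_1(c_2+c_3))=2\mu$. Hence $\Im\Gamma=2\mu f_0$, and $\Phi_\ell$ is closed exactly when $\mu=3\rho$.

Differentiating $\sum a_jdu_j=0$ gives
\begin{equation}\label{II}
T\,D^2\ell=-\textstyle\sum_jda_j\otimes du_j .
\end{equation}
Take the trace with respect to $|\zeta|^2$. On the left we get $9|w_1w_2w_3|^2\,T\,D^2\ell(Z,\bar Z)=9\rho^3NT\,D^2\ell(Z,\bar Z)$. On the right we get $\sum a_j\Delta u_j$, which equals $2\mu Q$ by \eqref{mu}. So $\mu=3\rho$ is equivalent to \eqref{E}.
\end{proof}

The equation is invariant under translations, under cyclic permutations of the indices, and under the rescaling $\ell\mapsto\lambda\,\ell(\cdot/\lambda)$, which multiplies $\Phi_\ell$ by $\lambda$.

A positive continuous function $g$ will be called a \emph{supersolution} if $g\,D^2\chi(Z,\bar Z)\le\beta$ at every point where a smooth function $\chi$ with $d\chi\in\mathcal U$ touches $g$ from below. Minima and positive locally uniform limits of supersolutions are supersolutions.

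\subsection{A particular solution and a barrier}\label{part}

(a) Write the points of $\bH^2$ as $(Aq_1,Bq_2)$, with $A,B\ge0$ and $(q_1,q_2)\in\Y$. The choice $\zeta=dA+i\,dB$, $w=A\xi+iB\eta$ gives the Euclidean metric, and
\[
u_1=\tfrac14A^4,\qquad u_2=\tfrac14B^4,\qquad \ell=\tfrac32A^2B^2,\qquad c=(B/A,\,A/B,\,0).
\]
By \eqref{mu} we have $\mu=3\rho$. So the corresponding form $\Phi_0$ is parallel, that is, it has constant coefficients on $\bH^2$.

The function $\ell$ is homogeneous of degree one in $y$. It is defined on the sector of angle $5\pi/3$ whose edges have normals $e^{i\phi_1}$ and $e^{i\phi_2}$, and $d\ell$ runs over the open arc of $\{\nu=1\}$ from $dy_1$ to $dy_2$. Its Hessian has rank one, and is nonnegative by \eqref{E}. We call it the \emph{flat solution}. A copy of it sits at each vertex of $D$. We extend each copy by zero and denote their maximum by $\ell_\flat$. This function is positive on $D^\circ$.

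(b) As $|p|\to\infty$ the triangle becomes equilateral, and the formulas for $N,T,Q$ give $\beta\to3/4$. If we take $w_j$ proportional to $e^{i\phi_j}+\tau e^{-i\phi_j}$, with $\tau\to0$, then
\[
1-z_j=-3\tau\,(e^{i\phi_j}+\tau e^{-i\phi_j})/(1+\tau^3).
\]
So the direction of $Z$ tends to a null direction. Since $p(Z)=1$, for large gradients \eqref{E} takes the form
\begin{equation}\label{large}
\ell\,\big(\Delta_0\ell+o(1)|D^2\ell|\big)=\big(\tfrac34+o(1)\big)|d\ell|^2 ,
\end{equation}
where $\Delta_0$ is the Euclidean Laplacian.

Let $n\le4$. Use polar coordinates $(r,\theta)$ on $C_n$, with $|\theta|\le(2n+3)\pi/6\le11\pi/6$. Fix $\frac14<\alpha<\gamma<\frac3{11}$, so that $\cos\gamma\theta$ has a positive lower bound. For $t\ge0$ put
\[
W_t=\Lambda f^4,\qquad f=(r^{1/4}+t\,r^\alpha)\cos\gamma\theta .
\]
Uniformly in $t$ we have $|dW_t|\asymp W_t/r\ge\Lambda/C$ and $|D^2W_t|\le CW_t/r^2$. Moreover
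\[
W_t\,\Delta_0W_t-\tfrac34|dW_t|^2=4\Lambda^2f^7\Delta_0f\le-C^{-1}W_t^2/r^2 .
\]
By \eqref{large} we can fix $\Lambda$ so large that every $W_t$ is a supersolution and $W_t\ge\ell_\flat$.

\subsection{Global existence}

A \emph{ramp} with label $(\phi,r,b)$, where $\phi\in[\phi_0,\phi_n]$, $r>0$ and $b\ge0$, is the affine function
\[
R(y)=r\big(\langle e^{i\phi},y\rangle-h(\phi)\big)-b .
\]
We call $r$ its slope. Let $R^+$ be $\max(R,0)$ on $P_\phi$ and zero on the rest of $D$. We say that $R$ is \emph{below} $g$ if $R^+\le g$ on $D^\circ$. An \emph{envelope} is a finite-valued supremum of functions $R^+$ which is at least $\ell_\flat$. An envelope is convex on each $\overline{P_\phi}$ and vanishes on $\partial D$. The function $\ell_\flat$ itself is the supremum over the ramps with $b=0$ and $\nu(dR)=1$.

\begin{lemma}\label{grad}
Let $f$ be an envelope.
\begin{itemize}
\item[(i)] Every subgradient of $f$ at a point of $D^\circ$ is the differential of a ramp below $f$ which touches $f$ at that point, and it lies in $\cO$.
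\item[(ii)] If $f$ solves \eqref{E} in the viscosity sense, then $f$ is smooth on $D^\circ$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) The ramps below $f$ which touch it at $y$ form a nonempty compact set. Their angles differ by less than $\pi$, so by the convexity property of $h$ this set is convex. Hence their differentials form the whole subdifferential. If such a ramp had $\nu(dR)<1$ or $dR=dy_j$, comparison with the flat solution would give $R(y)<\ell_\flat(y)\le f(y)$.

(ii) Over a compact set the subgradients stay in a compact subset of $\cO$, where the equation is uniformly elliptic. Let $R$ be a supporting plane at $y$. The weak Harnack inequality \cite[Ch.~4]{CC} bounds an $L^\epsilon$-mean of $f-R\ge0$, over the disc of radius $\delta$ about $y$, by $C\delta^2$. By convexity the same bound holds pointwise on a smaller disc. Thus $f\in C^{1,1}$, the equation holds almost everywhere with Lipschitz coefficients, and Schauder theory applies.
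\end{proof}

The estimates in (ii) are uniform for convex solutions whose values and gradients stay in fixed compact subsets of $(0,\infty)$ and $\cO$.

Call a continuous function $g\ge\ell_\flat$ on $D^\circ$ \emph{tame} if for each $r_0$ there is a compact set $B\subset D$ with the following property: every ramp of slope at most $r_0$ with $R^+\le g$ on $B\cap D^\circ$ is below $g$. The barriers $W_t$ with $t>0$ are tame, because they grow faster than linearly. The minimum of two tame functions is tame.

The next lemma adapts the convex envelope argument of \cite{ALL}. It also allows us to lengthen the edges. For $L\le L'$ componentwise, we mark the objects of $D_{L'}$ with a prime, and we put
\[
I_\phi=\operatorname{conv}\{v_j'-v_j:\ \phi\in[\phi_{j-1},\phi_j]\}.
\]
If $\delta\in I_\phi$, then $P'_\phi=P_\phi+\delta$. Two ramps with the same label $(\phi,r,b)$ are related by $R'(y+\delta)=R(y)$.

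\begin{lemma}\label{env}
Let $g$ be a tame supersolution on $D_L^\circ$, and let $L\le L'$. Let $g'$ be the supremum of the functions $R'^+$ on $D_{L'}$, taken over the labels of all ramps $R$ below $g$. Then $g'$ is a tame envelope and a supersolution, and
\begin{equation}\label{shift}
g'(y+\delta)\le g(y)\qquad\text{for } y\in P_\phi,\ \delta\in I_\phi .
\end{equation}
\end{lemma}

\begin{proof}
Write $g^*$ for the function obtained when $L'=L$. The difference $h'-h$ is the function $h$ of the polygon $L'-L$. Hence $\langle e^{i\psi},\delta\rangle\le(h'-h)(\psi)$ for $\delta\in I_\phi$ and $|\psi-\phi|<\pi$. It follows that
\begin{equation}\label{shift2}
g'(y+\delta)\le g^*(y)\qquad\text{for } y\in\overline{P_\phi},\ \delta\in I_\phi .
\end{equation}
This gives \eqref{shift}, which shows that $g'$ is finite and tame. The labels which define $\ell_\flat$ do not depend on $L$, so $g'$ is an envelope.

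Fix $y_0\in D_{L'}^\circ$. By compactness the supremum at $y_0$ is attained, by a ramp $R$ below $g$ with label $(\phi,r,b)$. Let $B$ be the compact set given by tameness for $r_0=r+1$, enlarged so as to contain the vertices. Extend $g$ by zero on $\partial D$. The extension is lower semicontinuous, so
\[
K=\{y\in B\cap\overline{P_\phi}:\ R(y)=g(y)\}
\]
is compact. Let $\mathbf t$ be the direction of $E_0$ if $\phi=\phi_0$, the direction of $E_n$ if $\phi=\phi_n$, and zero otherwise.

We claim that $y_0-I_\phi$ meets $\operatorname{conv}K+\R_{\ge0}\mathbf t$. If not, there is an affine function $M$ with $M>0$ on $y_0-I_\phi$, $M<0$ on $K$ and $dM(\mathbf t)\le0$. For small $\epsilon>0$ the angle $\phi_\epsilon$ of $R_\epsilon=R+\epsilon M$ lies in $[\phi_0,\phi_n]$, and $I_{\phi_\epsilon}\subset I_\phi$. Also $R_\epsilon\le g$ on $B\cap\overline{P_{\phi_\epsilon}}$. Indeed, points violating this inequality would accumulate on $K$ as $\epsilon\to0$, whereas $R_\epsilon<R\le g$ near $K$. At the vertices the inequality says that $R_\epsilon$ is a ramp, and by tameness it is below $g$. But $R'_\epsilon(y_0)>R'(y_0)$, a contradiction.

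Thus $y_0-\delta=\sum\theta_i\,y^{(i)}+\lambda\mathbf t$, where $\delta\in I_\phi$, $y^{(i)}\in K$, $\theta_i>0$, $\sum\theta_i=1$ and $\lambda\ge0$. From now on the sums run only over those $y^{(i)}$ which lie in $D^\circ$, since $R=g=0$ at the others. The function $g^*$ is convex on $\overline{P_\phi}$ and, like each $R^+$, it does not increase in the direction $\mathbf t$ there. So \eqref{shift2} gives, for small vectors $\xi_i$,
\[
g'\Big(y_0+\sum\theta_i\xi_i\Big)\le\sum\theta_i\,g(y^{(i)}+\xi_i),
\]
with equality when all $\xi_i=0$.

Suppose that $\chi$ touches $g'$ from below at $y_0$, and that $p=d\chi(y_0)\in\mathcal U$. By the theorem on sums \cite[Thm.~3.2]{CIL}, for each $\epsilon>0$ there are limiting subjets $(p,A_i)$ of $g$ at the points $y^{(i)}$ such that
\[
D^2\chi\Big(\sum\theta_i\xi_i,\sum\theta_i\xi_i\Big)\le\sum\theta_iA_i(\xi_i,\xi_i)+\epsilon\sum|\xi_i|^2
\]
for all $\xi_i$. Put $t_i=g(y^{(i)})/g'(y_0)$, so that $\sum\theta_it_i=1$. Take first $\xi_i=t_i\Re Z$ and then $\xi_i=t_i\Im Z$, add the two inequalities, and let $\epsilon\to0$. Since $g$ is a supersolution, we obtain
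\[
D^2\chi(Z,\bar Z)\le\sum\theta_it_i^2\,\frac{\beta}{g(y^{(i)})}=\frac\beta{g'(y_0)} .\qedhere
\]
\end{proof}

An \emph{admissible solution} is an envelope with bounded gradient which is a smooth solution of \eqref{E} on $D^\circ$. It has two kinds of scaling limits as $\lambda\to0$.
\begin{itemize}
\item The functions $\lambda\,\ell(\cdot/\lambda)$ on $D_{\lambda L}$ converge to a function $\ell^\infty$ on $C_n$. It is obtained by replacing $b$ with $0$ in the labels of all ramps below $\ell$.
\item If all $L_j>0$, the functions $\lambda^{-1}\ell(v_j+\lambda\,\cdot)$ converge on a sector of angle $5\pi/3$. The limit is the supremum over the ramps below $\ell$ with $b=0$ and $\phi\in[\phi_{j-1},\phi_j]$, because the tangent ramps at points tending to $v_j$ subconverge to such ramps.
\end{itemize}
Both limits are envelopes, homogeneous of degree one. By Lemma \ref{grad} they are admissible solutions, and the convergence is smooth in the interior.

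\begin{proposition}\label{exist}
Let $n\le4$. For every $L$ with positive entries there is an admissible solution $\ell_L$ on $D_L$, and these solutions can be chosen so that $\ell_L^\infty$ does not depend on $L$.
\end{proposition}

\begin{proof}
We use Perron's method, as in \cite[\S4]{CIL}. Let $\mathcal S_L$ be the set of tame envelopes on $D_L$ which are supersolutions, and let $\ell=\ell_L$ be its infimum. Lemma \ref{env}, applied to $W_t$ on $C_n$ with $t>0$, shows that $\mathcal S_L$ is not empty. Letting $t\to0$ in \eqref{shift}, we see that the ramps below $\ell$ have slope at most $\Lambda$.

If $f_1,f_2\in\mathcal S_L$, then $\min(f_1,f_2)^*\in\mathcal S_L$. Hence $\ell$ is the locally uniform limit of a decreasing sequence $f_m\in\mathcal S_L$. It is therefore an envelope and a supersolution.

Suppose that $\ell$ is not a subsolution. Then some smooth $\chi$ touches $\ell$ strictly from above at a point $y_0$, with $\chi\,D^2\chi(Z,\bar Z)<\beta$ there. Note that $d\chi(y_0)\in\cO$, by Lemma \ref{grad}. We have $\ell(y_0)>\ell_\flat(y_0)$, since otherwise $\chi$ would touch a flat solution from above. Choose a small disc about $y_0$, and then a small $\epsilon>0$. The function $\chi-\epsilon$ is a supersolution larger than $\ell_\flat$ on the disc, and for large $m$ it exceeds $f_m$ near the boundary of the disc. Let $g$ be $\min(f_m,\chi-\epsilon)$ on the disc and $f_m$ elsewhere. This is a tame supersolution, so $g^*\in\mathcal S_L$. But $g^*(y_0)<\ell(y_0)$, a contradiction. By Lemma \ref{grad}, $\ell$ is admissible.

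If $L\le L'$, Lemma \ref{env} gives $\ell_{L'}(y+\delta)\le\ell_L(y)$, and hence $\ell_{L'}^\infty\le\ell_L^\infty$. By scale invariance, $\ell^\infty_{\lambda L}=\ell^\infty_L$. Each vector with positive entries is dominated by a multiple of any other, so $\ell_L^\infty$ is independent of $L$.
\end{proof}

\subsection{Extendability over the singular orbits $\Sg^3$}\label{edges}

Let $\ell$ be an admissible solution and let $E$ be an edge of positive length. By symmetry we assume that its normal is $e^{i\phi_1}$. On the strip over $E$ we use two coordinates: the distance $x$ from $E$, so that $dx=dy_1$, and $s=y_2-y_3$. Let $d(s)$ be the distance along $E$ to the nearest vertex. Put
\[
v=\ell-x,\qquad \eps=c_2+c_3,\qquad \vartheta=c_2-c_3,\qquad \kappa=\sqrt{\rho/\eps}.
\]
The constants in this subsection depend only on $\sup|d\ell|$.

\begin{lemma}\label{edge}
There are a constant $C_0$ and a function $\kappa_0(s)>0$, with $\kappa_0^4\asymp d$ and $\kappa_0^4$ uniformly Lipschitz, such that for $x\le d/C_0$
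\[
\eps\asymp\sqrt{x/d},\qquad \kappa=\kappa_0(s)\,(1+O(\eps)).
\]
Where $d\asymp1$, the first derivatives of $\kappa,\eps,\vartheta$ with respect to $(\rho,s)$ are $O(1/\rho)$.
\end{lemma}

\begin{proof}
\emph{Step 1: $d\ell\to dx$ uniformly as $x/d\to0$.} Take a sequence of points with $x/d\to0$, possibly for different solutions with the same gradient bound. Rescale about their feet on $E$ so that $x=1$. A subsequence converges to a convex Lipschitz function on the half-plane, which is at least $x$ and vanishes on the whole boundary line. Such a function $f$ depends on $x$ alone. If its slope exceeded $1$ somewhere, then for all larger $x$ it would solve \eqref{E}, with gradient in a compact subset of $\cO$. This would give $f''\ge1/(Cx)$, contradicting the Lipschitz bound. So $f=x$, and the gradients converge by convexity. By Lemma \ref{shape}, $\eps$ is as small as we wish when $C_0$ is large.

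\emph{Step 2: rough bounds.} We have $|\vartheta|\le\eps$ and $c_1=(1-c_2c_3)/\eps$. Let $O_m$ denote a smooth function of $(\eps,\vartheta)$ which vanishes to order $m$ at the origin. Then \eqref{az} and \eqref{p} give
\begin{equation}\label{cusp}
\begin{gathered}
v_x=\eps^2(1+O_2),\qquad v_s=\tfrac12\eps^3\vartheta\,(1+O_2),\qquad \beta=\eps^2(1+O_2),\\
dx(Z)=1+O_2,\qquad \eps\,ds(Z)=2i+O_1 .
\end{gathered}
\end{equation}
Multiply $Z$ by a phase which makes $ds(Z)$ imaginary. Since $D^2v\ge0$ and $\ell\ge x$, equation \eqref{E} yields $0\le v_{xx}\le2v_x/x$. Therefore $v\le xv_x\le3v$. Together with $|v_s|\le Cv_x^2$, this gives
\begin{equation}\label{lip}
|\partial_s(x^2/v)|\le C .
\end{equation}
Comparison with the flat solution at the nearest vertex gives $v\ge x^2/(Cd)$.

\emph{Step 3: rescaling.} Fix $(x_0,s_0)$, put $\eps_0^2=v_x(x_0,s_0)$, and set
\[
X=\frac x{x_0},\qquad S=\frac{\eps_0(s-s_0)}{x_0},\qquad V=\frac v{\eps_0^2x_0}.
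\]
Since $x_0/\eps_0\le C\sqrt{x_0d}$, we can enlarge $C_0$ so that Step 2 applies on the box $\frac12\le X\le2$, $|S|\le1$. On this box it gives $V\asymp1$, $V_X\asymp1$ and $|V_S|\le C\eps_0$. The equation becomes
\[
(X+\eps_0^2V)\;D^2V(Z',\bar Z')=\beta/\eps_0^2,\qquad Z'=\big(dx(Z),\,\eps_0\,ds(Z)\big).
\]
By \eqref{cusp}, $\eps/\eps_0$ and $\vartheta$ are smooth functions of $(V_X,V_S)$, with bounds independent of $\eps_0$. So this equation is uniformly elliptic, and its coefficients are uniformly smooth and do not involve $S$. As in Lemma \ref{grad}(ii), all derivatives of $V$ are bounded on a smaller box.

The function $V_S$ solves the homogeneous linearized equation, so $V_{SS}$ and $V_{SX}$ are $O(\eps_0)$. At $(X,S)=(1,0)$ the equation now reads $V_{XX}=1+O(\eps_0)$. In other words,
\[
x\,\partial_x\log(v_x/x)=O(\eps).
\]
In particular $v_x/\sqrt x$ increases with $x$, so that $\int_0^x\eps\,dx/x\le C\eps$. It follows that $v_x/x=U(s)(1+O(\eps))$ for some $U(s)>0$.

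We have $U\ge1/(Cd)$ by Step 2, and $U\le C/d$ by evaluating at $x=d/C_0$. By \eqref{lip}, $1/U$ is Lipschitz. Since $\kappa^4=2\ell/(3\eps^2)$, we may take $\kappa_0^4=2/(3U)$. Finally, where $d\asymp1$ the box has sides of length $\asymp\rho$ in the coordinates $(\rho,s)$. This proves the last statement.
\end{proof}

We also need the following regularity statement, in the spirit of \cite{DK}.

\begin{lemma}\label{reg}
A weakly closed $\Spin(7)$-structure of class $C^\alpha$, $0<\alpha<1$, is smooth in harmonic coordinates. Its derivatives there are locally bounded in terms of the $C^\alpha$ norms of the form and of the inverse metric.
\end{lemma}

\begin{proof}
A $C^\alpha$ metric has harmonic coordinates of class $C^{1,\alpha}$. In them, $\Phi$ is a $C^\alpha$ weak solution of the first order system in divergence form
\[
d\Phi=0,\qquad \partial_a\big(\sqrt{\det g}\,g^{ab}\big)=0 .
\]
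We check that its symbol at a covector $\theta\neq0$ is injective. The orbit $\mathrm{GL}(8,\R)\cdot\Phi$ has dimension $43$. The restriction of $\Phi$ to $\ker\theta$ is the $4$-form of a $\G_2$-structure, whose orbit is open in a space of dimension $35$. So the variations with $\theta\wedge\dot\Phi=0$ form a space of dimension $8$, and they must be the forms $\theta\wedge\iota_X\Phi$. For these $\dot g=\theta\otimes X^\flat+X^\flat\otimes\theta$, and the symbol of the second equation gives $|\theta|^2X=0$.

Difference quotients of $\Phi$ therefore solve linear overdetermined elliptic systems in divergence form, with uniformly $C^\alpha$ coefficients. Each use of the interior Schauder estimate gains $\alpha$ in the H\"older exponent, and iteration proves the lemma.
\end{proof}

\begin{proposition}\label{extend}
Let $\ell$ be an admissible solution. Then $\Phi_\ell$ extends to a smooth torsion-free structure over the interior of each edge. The part of $\M_n$ over the open edge $E_j$ is a Cayley submanifold, and for $0<j<n$ its volume is $\pi^2L_j/\sqrt3$.
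\end{proposition}

\begin{proof}
Choose the phase so that $w_1>0$. Then \eqref{tri} and \eqref{W} give
\[
\begin{gathered}
w=\frac\rho\kappa\,\xi+\kappa(i-c_3)\,\eta,\qquad d\rho=\kappa\Re\big(\zeta\,(1+c_2c_3-i\vartheta)\big),\\
ds=3\kappa^3\Re\big(\zeta\,(2i+O_1)\big).
\end{gathered}
\]
Over a neighbourhood of the open edge we use the chart $(q,s,q_2)\in\bH\times\R\times\Sg^3$, where $q=\rho q_1$. The forms $d\rho,\rho\xi^a$ are an orthonormal coframe on $\bH\setminus\{0\}$. By Lemma \ref{edge} we have, locally, $\Phi_\ell=\Psi+O(\rho)$, where $\Psi$ is the form \eqref{Phi} built from
\[
\zeta=\frac{d\rho}{\kappa_0}-\frac{i\,ds}{6\kappa_0^3},\qquad w=\frac\rho{\kappa_0}\,\xi+i\kappa_0\,\eta .
\]
Comparing with \S\ref{part}(a), we see that $\Psi$ is the pull-back of the constant form $\Phi_0$ by the linear map
\[
(\dot q,\dot s,\dot q_2)\mapsto\Big(\frac{\dot q}{\kappa_0},\ \kappa_0\dot q_2-\frac{\dot s\,q_2}{6\kappa_0^3}\Big)\in\bH^2 .
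\]
Hence $\Psi$ is a Lipschitz $\Spin(7)$-structure across $q=0$.

The first derivatives of $\Phi_\ell$ in this chart are $O(1/\rho)$. We use this bound for pairs of points at distance less than $\rho^2$, and the estimate $\Phi_\ell=\Psi+O(\rho)$ for the other pairs. It follows that $\Phi_\ell$ is of class $C^{1/2}$. It is bounded, and closed off a submanifold of codimension four, so it is weakly closed. By Lemma \ref{reg}, the harmonic coordinates form a smooth atlas in which $\Phi_\ell$ is smooth.

On $\{q=0\}$ the form $\Psi$ restricts to $\frac16\,ds\wedge\eta^{123}$, which is a volume form of the induced metric. Along $E_j$ the coordinate $s$ varies by $\sqrt3L_j$, and $\Sg^3$ has volume $2\pi^2$.
\end{proof}

\begin{remark}\label{conv}
These estimates are uniform under rescaling. We use them to compare an admissible solution with its homogeneous limit, at a vertex or at infinity.

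Near the two edges we identify the two domains by matching the coordinates $(\rho,s)$, and away from the edges by matching $y$. On the overlap, where $x\asymp d$, the rescaled solutions converge smoothly. So the two identifications are asymptotic to each other and can be patched with a cut-off. By the uniform estimate $\kappa=\kappa_0(1+O(\eps))$, the convergence of $\kappa$ in the interior implies the convergence of $\kappa_0$.

Hence the rescaled $4$-forms converge uniformly on annuli, singular orbits included, and they are bounded in $C^{1/2}$. By Lemma \ref{reg} they converge smoothly in the sense of Cheeger and Gromov.
\end{remark}

\subsection{Extendability over the fixed points}

The main point is to identify the scaling limit at a vertex.

\begin{lemma}\label{unique}
The flat solution is the only homogeneous admissible solution on the sector of angle $5\pi/3$.
\end{lemma}

\begin{proof}
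We may assume that the edges have normals $e^{i\phi_1}$ and $e^{i\phi_2}$. By Lemma \ref{grad}(i), $d\ell$ is a nonnegative combination of $dy_1$ and $dy_2$, so $c_3\le c_1,c_2$. By Lemma \ref{edge}, $c_3\to0$ at both edges. If $c_3\equiv0$, every tangent plane of $\ell$ is a tangent plane of the flat solution, and then $\ell=\ell_\flat$.

Otherwise $c_3$ has a positive maximum on an interior ray. On this ray write
\[
c=c_3,\qquad b=c_1+c_2,\qquad m=c_1c_2,\qquad\text{so that}\quad m+bc=1 .
\]
The triangle is not equilateral. Hence $b>2c$, $3c^2<1$ and $3m-1=c_1(c_2-c)+c_2(c_1-c)>0$.

The $c_j$ are functions of a parameter $t$ which labels the rays, and their derivative is not zero because $D^2\ell\ne0$. Using the constraint in \eqref{tri}, we can choose $t$ so that on our ray
\[
(c_j')=(c_1+c,\,-c_2-c,\,0),\qquad (c_j'')=(c_1+c,\,c_2+c,\,0)+\lambda\Big(\frac{-b}{c_2+c},\,0,\,1\Big),
\]
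where $\lambda\le0$.

By homogeneity $a\cdot u=0$. Since $a\cdot du=0$, we also have $a'\cdot u=0$ and $(a''\cdot u)\,dt=-a'\cdot du$. By \eqref{II}, equation \eqref{E} becomes
\begin{equation}\label{ode}
\ell\,N\,|a'\cdot z|^2=9\,Q\;a''\cdot u .
\end{equation}
At a suitable point of the ray, the relations $a'\cdot u=a\cdot u=0$ give
\[
\begin{gathered}
u_1=c_2(c_2+c),\qquad u_2=c_1(c_1+c),\\
\ell=\frac{3(1+c^2)(3m-1)}{1-3c^2},\qquad bm-cu_3=\frac Q{1-3c^2}>0 .
\end{gathered}
\]
From \eqref{az} we get $a'\cdot z=\frac6b\big(c_1-c_2+i(3m-1)\big)$, and so $|a'\cdot z|^2=36Q/b$. Moreover $N=b(1+c^2)$, and
\[
a''\cdot u=6(1+c^2)(3m+1)-6\lambda\,(bm-cu_3)\ge6(1+c^2)(3m+1).
\]
Thus \eqref{ode} implies $2(1+c^2)(3m-1)\ge(1-3c^2)(3m+1)$. Using $m+bc=1$ and $c>0$, we can rewrite this as
\[
16cm+bc^2\ge3bm+3b^2c .
\]
But $6cm<3bm$, $10cm\le\frac52b^2c$ and $bc^2<\frac12b^2c$. This is a contradiction.
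\end{proof}

\begin{proposition}\label{vertex}
Let all $L_j>0$, and let $\ell$ be an admissible solution on $D_L$. Then $\M_n$ has a smooth structure in which $\Phi_\ell$ is a smooth $\G$-invariant torsion-free $\Spin(7)$-structure.
\end{proposition}

\begin{proof}
It remains to consider the point over a vertex. By Lemma \ref{unique} and Remark \ref{conv}, a punctured neighbourhood of it is bi-Lipschitz to a punctured ball in $\bH^2$, and $f:=|\Rm|=o(r^{-2})$, where $r$ is the Euclidean radius. The metric is Ricci-flat, so $\Delta f\ge-Cf^2\ge-o(1)\,r^{-2}f$ weakly.

Put $f_m=\min(f,m)$ and test this inequality with $\chi^2ff_m^2$, where $\chi$ is a cut-off function supported in a small ball. An additional cut-off at radius $\delta$ contributes $O(m^2\delta^{-2}\delta^{-4}\delta^8)$, which tends to zero with $\delta$. Hardy's inequality absorbs the term containing $o(1)\,r^{-2}$, and we obtain
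\[
\int r^{-2}\chi^2f^2f_m^2\le C\int|d\chi|^2f^4 .
\]
Letting $m\to\infty$ gives $\Rm\in L^4$.

We now apply the removable singularity theorem of Bando, Kasue and Nakajima \cite[Thm.~5.1]{BKN}. It states that an Einstein metric in dimension $8$ extends as a smooth orbifold metric across an isolated singular point, provided that small punctured neighbourhoods are connected, $\Rm\in L^4$, the Sobolev inequality holds, and the balls about the point have volume $O(r^8)$. The remaining hypotheses follow from the bi-Lipschitz equivalence. The orbifold group is trivial, since a punctured ball is simply connected.

The form $\Phi_\ell$ is parallel, so it extends smoothly as well. The group $\G$ acts by isometries, and hence smoothly.
\end{proof}

\section{The Main Theorem}

We call a complete $\Spin(7)$-manifold \emph{asymptotically conical} with link $\Sigma$ if two conditions hold. First, outside a compact set it can be identified with the end of the $\Spin(7)$-cone over the closed manifold $\Sigma$, in such a way that the difference of the two $4$-forms tends to zero at infinity. Second, its rescalings converge to this cone smoothly away from the apex. Such a manifold has Euclidean volume growth and quadratic curvature decay.

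\begin{theorem}\label{Main}
There are inhomogeneous proper NP-structures on $\Sigma_3=\Sg^3\times\Sg^4$ and on $\Sigma_4=\Sg^7$ with the following property. Let $n\in\{3,4\}$, and let $V_1,\dots,V_{n-1}$ be arbitrary positive numbers. Then $\M_n$ carries a complete metric with holonomy equal to $\Spin(7)$ such that
\begin{itemize}
\item[(i)] $\G=\SU(2)^3$ acts with cohomogeneity two and preserves the $\Spin(7)$-structure;
\item[(ii)] $\M_n$ is asymptotically conical with link $\Sigma_n$;
\item[(iii)] $\M_n$ deformation retracts onto a chain of $n-1$ embedded Cayley $4$-spheres, of volumes $V_1,\dots,V_{n-1}$.
\end{itemize}
\end{theorem}

\begin{remark}
A metric with holonomy $\Spin(7)$ determines its $4$-form up to sign. It therefore determines the group of periods $\sum\mathbb ZV_j\subset\R$. So each isometry class occurs for at most countably many values of the parameters, and all $n-1$ parameters are effective.
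\end{remark}

\begin{proof}[Proof of Theorem \ref{Main}]
Take $L_j=\sqrt3\,V_j/\pi^2$, and let $\ell=\ell_L$ be given by Proposition \ref{exist}. By Proposition \ref{vertex}, $\Phi_\ell$ is a smooth torsion-free structure on $\M_n$ which satisfies (i).

The part of $\M_n$ over a bounded edge $E_j$ is a component of the fixed point set of $\G_j$, and so it is a smooth submanifold. On it $\G$ acts with two fixed points and principal orbit $\Sg^3$, so it is a $4$-sphere. Now (iii) follows from \S\ref{domain} and Proposition \ref{extend}.

By Proposition \ref{extend}, the homogeneous solution $\ell^\infty$ defines a smooth torsion-free structure $\Phi^\infty$ over $C_n\setminus\{0\}$. It does not depend on the $V_j$. We show that it is a Riemannian cone. The dilations $y\mapsto e^{4t}y$ are generated by a vector field $\mathcal V$ with $\mathcal L_{\mathcal V}\Phi^\infty=4\Phi^\infty$. So $\nabla\mathcal V-\mathrm{Id}$ takes values in $\mathfrak{spin}(7)$. As a $2$-form it equals $\frac12d\mathcal V^\flat$. This is a multiple of $\sigma$, because $\mathcal V$ is invariant and orthogonal to the orbits. Since $\mathfrak{spin}(7)$ contains no nonzero decomposable $2$-form, we get $\nabla\mathcal V=\mathrm{Id}$.

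Hence $\Phi^\infty$ is the cone over the closed manifold $\Sigma_n=\{|\mathcal V|=1\}$, which carries a $\G$-invariant NP-structure. The action on $\Sigma_n$ has cohomogeneity one. Its principal isotropy is $\mathrm H$, and its singular isotropy groups along a normal geodesic are $\G_0\mathrm H$ and $\G_n\mathrm H$. For $n=3$ these coincide, and $\Sigma_3$ is the double of $\Sg^3\times D^4$, that is, $\Sg^3\times\Sg^4$. For $n=4$ they are different, and up to a permutation of the factors we have the group diagram of $\Sg^7\subset\bH^2$.

Remark \ref{conv} now gives (ii), and with it completeness. By Proposition \ref{links} below, $\Sigma_n$ is proper and inhomogeneous.

Finally, $\M_n$ is simply connected. If its holonomy were a proper subgroup of $\Spin(7)$, it would carry a parallel $1$-form or $2$-form of unit length \cite{Br}. This would pass to the limit of the rescalings and give a parallel form of the same degree on the cone. That is impossible, since $\Sigma_n$ is proper.
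\end{proof}

\begin{proposition}\label{links}
The NP-structures on $\Sigma_3$ and $\Sigma_4$ are proper, and their metrics are not homogeneous.
\end{proposition}

\begin{proof}
Both links are simply connected. Neither is a round sphere. Otherwise the Bishop--Gromov theorem would force $\M_n=\R^8$, whereas $b_4(\M_n)>0$.

By \cite{Ba}, the Killing spinors orthogonal to the defining one therefore form a space of dimension at most two. Clifford multiplication identifies it with a $\G$-invariant space of vector fields of constant length. The group $\G$ has no nontrivial real representation of dimension at most two, so these vector fields are invariant. The isotropy representation $\R^3\oplus\R^4$ at a singular orbit has no nonzero fixed vector, so they vanish (compare \cite[\S4]{P}). Thus $\Sigma_n$ is proper. In particular, the identity component of its isometry group preserves the NP-structure.

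By \cite{FKMS}, a compact simply connected homogeneous proper NP-manifold is the squashed sphere, the Berger space or an Aloff--Wallach space. This excludes $\Sigma_3$. If $\Sigma_4$ were homogeneous, it would be the squashed sphere. The action of $\G$ would be the standard one, because $\Sp(2)\cdot\Sp(1)$ contains only one connected subgroup locally isomorphic to $\G$, up to conjugation.

To exclude this, we count the principal orbits on which two of the three lengths $|w_j|$ agree. On the squashed sphere, by \cite[\S3.1(c)]{P}, their squares are proportional to
\[
t\,(\tfrac54-t),\qquad (1-t)(\tfrac14+t),\qquad \tfrac14\qquad\qquad(0<t<1).
\]
So there are three such orbits, at $t=\frac14,\frac12,\frac34$.

On $\Sigma_4$, the angle of the tangent ramp of $\ell^\infty$ varies continuously from $\phi_0=0$ to $\phi_4=8\pi/3$. Whenever it is a multiple of $\pi/3$, two of the $c_j$ agree by \eqref{p}, and then two of the $|w_j|$ agree by \eqref{tri}. So there are at least seven such orbits.
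\end{proof}

\begin{remark}
Removing one singular orbit from $\Sigma_3$ or $\Sigma_4$ leaves a $\G$-invariant NP-structure on $\Sg^3\times\R^4$. By \cite[\S4]{P}, it belongs to the family $\mathcal F_a$ constructed there. So this family has inhomogeneous members which extend over each of its two possible equivariant compactifications.
\end{remark}

\begin{remark}
For $n=1$ the construction returns flat $\R^8$, and $\M_2$ is the $\G$-manifold which carries the Bryant--Salamon metric. For $n\ge5$ the angle of $C_n$ exceeds $4\pi$, and the barrier of \S\ref{part}(b) is not available. We make no claim about these values of $n$. Nor do we prove that the metrics of Theorem \ref{Main} are determined by the volumes $V_j$.
\end{remark}

\end{document}
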